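\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sR}{\mathcal R}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\MT}{\mathrm{MT}}
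\newcommand{\pt}{\mathrm{pt}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\scan}{scan}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\addtocounter{section}{-1}
\title{A motivic Madsen--Weiss theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 14F42; Secondary 14H10, 14C15, 55P47}

\begin{abstract}
Over a field of characteristic zero, we identify the stable moduli space of smooth curves, up to slice completion, with the infinite $\P^1$-loop space of a Thom spectrum. In particular the two have the same integral motivic cohomology. We give applications to Levine's questions on the algebraic gluing of curves with boundary components.
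\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Gamma_{g,n}$ be the mapping class group of an oriented surface of genus $g$ with $n\ge1$ boundary circles. Sewing on a torus with two holes gives a map $\Gamma_{g,n}\to\Gamma_{g+1,n}$. Harer \cite{Harer} showed that the homology of these groups stabilizes, and that the limit does not depend on $n$. Tillmann \cite{Tillmann} found that the limit is the homology of an infinite loop space. Madsen and Weiss \cite{MW} identified this space as $\Omega^\infty_0\mathbb{CP}^\infty_{-1}$. Mumford's conjecture is the rational part of their theorem.

The group $\Gamma_{g,n}$ is classified by the moduli space $M_g^n$ of smooth curves with $n$ points and non-zero tangent vectors, so one can ask for a version of this theorem for algebraic cycles. The first difficulty is that sewing is not an algebraic operation. Levine \cite[\S8]{Tub} used his punctured tubular neighborhoods to define it in the motivic stable homotopy category. Gluing repeatedly with a fixed $E\in M_1^2(k)$, he obtained a stable moduli object $M_{\infty,n}$, and proposed its cohomology as the stable motivic cohomology, or $K$-theory, of curves. He asked whether $M_{\infty,n}$ depends on $E$, whether it depends on $n$, and whether gluing has a Hopf algebra completion.

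The Madsen--Weiss theorem has since been reproved \cite{GMTW,GRW}, and Mumford's conjecture has been proved by means of branched covers \cite{Bianchi,DP,Aumonier}. All of this concerns singular cohomology. Chow rings of moduli of curves have been computed in small genus; see the survey \cite{Larson}. On the motivic side, a large class of infinite $\P^1$-loop spaces has been described by moduli of zero-dimensional schemes \cite{GP,EHKSY}.

In this paper we prove a motivic Madsen--Weiss theorem with integral coefficients. Let $k$ be a field of characteristic zero, let $\MT$ be the motivic Thom spectrum of minus the tautological line bundle on $\P^\infty$, and let $\Omega^\infty_0\MT$ be the degree zero part of its infinite $\P^1$-loop space. We construct a map
\[
M_{\infty,n}\to\Sigma^\infty(\Omega^\infty_0\MT)_+
\]
and show that it is an isomorphism on all slices (Theorem~\ref{thm:main}). Hence
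\[
H^{*,*}(M_{\infty,n},\Z)\cong H^{*,*}(\Omega^\infty_0\MT,\Z),
\]
and the same holds for algebraic cobordism and algebraic $K$-theory. After slice completion this answers Levine's three questions. If $k$ has finite cohomological dimension, for instance if $k=\mathbb C$, the motives of the two sides with finite coefficients are isomorphic without any completion (Corollary~\ref{cor:finite}). Neither Harer's theorem nor the topological Madsen--Weiss theorem is used.

The proof replaces the cobordism category by the category of \emph{all} integral projective curves with a marked point, the morphisms being the finite birational maps. Plane models show that its classifying space is contractible. Passing to germs at the singular points maps it to a space $\sG$, and the fibers are moduli spaces of smooth curves with boundary components. We show that $\sG$ is a delooping of $\Omega^\infty\MT$, and that the fibers all become the same after stabilization. Both statements hold up to slice completion and are proved by induction on the slices.

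Several ideas come from elsewhere. We scan as in \cite{GRW}, and filter by singularity types as in the work of Kazarian and Sz\H ucs \cite{Szucs}. Germs of branched covers appear as a delooping in \cite{Bianchi}. Birational arguments are applied to motivic infinite loop spaces in \cite{BE}, and an induction along discriminants is used in \cite{Aumonier}. Our contractibility statements resemble those of Gaitsgory \cite{Gaitsgory}, and the last step is a form of the group completion theorem \cite{MS}.

Like Levine's questions, our results concern the limit $g\to\infty$. We do not obtain a stable range for the Chow groups of an individual $M_g^n$, and we do not compute the cohomology of $\Omega^\infty_0\MT$ by generators and relations.

\section{Slices and other preliminaries}
\subsection{Notation}\label{sec:notation}
Throughout, $k$ has characteristic zero, and we work with $\infty$-categories. A \emph{space} is a presheaf of spaces on $\Sm/k$, extended to essentially smooth schemes by colimits. Sheaves are Nisnevich sheaves, and \emph{stalks} are values on henselian local schemes. The words equivalence, contractible and connected refer to $\A^1$-homotopy theory \cite{MV}.

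Put $T=\A^1/(\A^1\setminus0)$, and let $\SH(S)$ be the category of $T$-spectra over $S$. For a presheaf $X$ on $\Sm/S$, we write $[X]\in\SH(S)$ for $\Sigma^\infty X_+$. For $p$ smooth, $p_\sharp$ is the left adjoint of $p^*$. An object $G\in\SH(k)$ has an underlying $S^1$-spectrum $\omega^\infty G$ and an underlying space $\Omega^\infty G$. The $S^1$-spectrum of a commutative monoid $X$ is $B^\infty X$.

A $T$-spectrum or $S^1$-spectrum is \emph{$q$-effective} if it lies in the localizing subcategory generated by the $T^q\wedge X_+$, $X$ smooth. We write $f_q$ for the $q$-effective cover, $L_q=\mathrm{id}/f_q$ and $s_q=f_q/f_{q+1}$. These functors preserve colimits. An object killed by $f_q$ is \emph{$q$-local}. A \emph{slice equivalence} is a map whose cone is $q$-effective for every $q$. We use the following known results.

\begin{enumerate}
\item[(A)] If $V\subset X$ is open in a smooth scheme, with complement of codimension $\ge q$, then $X/V$ is $q$-effective; this follows from purity \cite{MV}. Hence if $V$ is dense, $p:X\to\Spec k$ is the structure map and $\sE\in\SH(X)$ is $q$-effective, then $p_\sharp(\sE|_V)\to p_\sharp\sE$ has $(q+1)$-effective cone. In particular $s_0[X]$ is a birational invariant. This extends to smooth algebraic stacks, using an atlas through which all field-valued points lift \cite[Th\'eor\`eme 6.3]{LMB}.
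\item[(B)] Over a noetherian scheme $S$ of finite dimension, an object of $\SH(S)$ is $q$-effective if its pull-back to each point is \cite[Proposition B.3]{BH}.
\item[(C)] The functor $\omega^\infty$ preserves $q$-effective objects, and $\Omega_{\P^1}$ takes $(q+1)$-effective $S^1$-spectra to $q$-effective ones \cite[\S\S7, 9]{Coniveau}; see also \cite{BE}.
\item[(D)] For $Y$ smooth, the $S^1$-spectrum of the $\Gamma$-sheaf
\[
I\mapsto\colim_N\underline{\Hom}((\P^1)^{\wedge N},T^N\wedge Y_+\wedge I)
\]
is equivalent to $\omega^\infty[Y]$ by the canonical map \cite[\S\S10, 11]{GP}.
\item[(E)] A space is connected if its values on fields are connected. Connected commutative monoids in motivic spaces are the same as $1$-connective $S^1$-spectra, and on these $\Omega_{\G_m}$ preserves connectivity \cite{Morel1,Morel2}.
\end{enumerate}

Let $\gamma$ be the tautological line bundle on $\P^{N-1}$. The $T$-spectrum $\MT$ has $N$th space $\Th(\sO^N/\gamma)$. It has one cell $T^i$ for each $i\ge-1$, and the two lowest cells form $T^{-2}\wedge\P^2$, a shift of the cone of the Hopf map $\eta$. The only possible negative homotopy sheaf of $\omega^\infty\MT$ is thus the cokernel of $\eta:K^{MW}_0\to K^{MW}_{-1}$, which is zero \cite{Morel2}. We put
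\[
W=\Omega^\infty\MT,\qquad BW=\Omega^\infty(S^1\wedge\MT).
\]
The space $BW$ is connected, and its loop space is $W$.

\subsection{Contractions and base change}
A map of sheaves is an equivalence if, locally on the target, its fibers are contractible sheaves on $\Sm/S$. This is so when they are torsors under sheaves of $\sO$-modules; we then say that the map has \emph{affine fibers}. We use one other criterion.

\begin{lem}\label{lem:contract}
Let $V=\bigcup V_r$ be an increasing union of subsheaves of a sheaf of $\sO$-modules on $\Sm/S$. Suppose that for each $r$ there are a section $w$ and an $r'$ such that $v+\lambda w$ and $\lambda v+w$ lie in $V_{r'}$ for all $v\in V_r$ and $\lambda\in\A^1$. Then $V$ is contractible. One may replace $\lambda v$ by a scaling with positive weights.
\end{lem}

\begin{proof} The two homotopies join $V_r\to V_{r'}$ to the constant map $w$.\end{proof}

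The next lemma is a local form of \cite[Proposition A.0.1]{EHKSY}.

\begin{lem}\label{lem:Kan}
Let $S$ be affine and essentially smooth, and let $F$ be a set-valued functor on $\sO(S)$-algebras that preserves filtered colimits. Suppose that $F$ takes surjections of henselian local algebras to surjections, and preserves the fiber product of two such surjections. Then $F$ is Nisnevich-locally a colimit of smooth $S$-schemes. Consequently the formation of $[F]\in\SH(S)$ commutes with pull-back to any essentially smooth $k$-scheme over $S$, and with $p_\sharp$.
\end{lem}

\begin{proof}
Resolve a henselian local algebra $A$ by a simplicial algebra $A_\bullet$ whose terms are henselizations of polynomial algebras. The matching objects are iterated fiber products of surjections of henselian local algebras, so $F(A_\bullet)\to F(A)$ is a trivial Kan fibration. The same holds for every smooth affine $S$-scheme. Hence the left Kan extension $F'$ of $F$ from smooth algebras satisfies $|F'(A_\bullet)|\simeq F'(A)$. As $F'$ and $F$ agree on each $A_n$, they agree on $A$.
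\end{proof}

\subsection{Specialization}
Let $j:\G_m\to\A^1$ be the inclusion and $J=j_*\one$. The global sections of $J$ are dual to $[\G_m]$. They map isomorphically to the fiber $J_0$ at the origin, since by purity both are the cone of the same map $T^{-1}\to\one$. Evaluation at $1\in\G_m$ thus gives a ring map $\epsilon:J_0\to\one$.

Take $\sF\in\SH(S\times\A^r)$, $G\in\SH(S)$, and a map $\phi$ from $\sF$ to the pull-back of $G$, defined over $S\times\G_m^r$. By purity, the direct image of this pull-back on $S\times\A^r$ is $G\boxtimes J^{\boxtimes r}$. So $\phi$ extends uniquely to $\sF\to G\boxtimes J^{\boxtimes r}$. Restricting to the origin and applying $\epsilon$ gives
\[
\spe(\phi):\sF_0\to G.
\]

\begin{lem}\label{lem:sp}
(1) The map $\spe(\phi)$ is natural in $(\sF,G,\phi)$. It commutes with pull-back, $p_\sharp$ and smash product in the variable $S$.

(2) If $\sF$ is pulled back from $S$, then $\spe(\phi)$ is the fiber of $\phi$ at $(1,\dots,1)$.

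(3) One may compute $\spe(\phi)$ on the diagonal of $\A^r$. If $\phi$ is a composite of such maps in one variable at a time, then $\spe(\phi)$ is the composite of their specializations.
\end{lem}

\begin{proof}
Part (1) is clear. In (2), the extension of $\phi$ is a global section, so we can use the definition of $\epsilon$. Part (3) holds because $\epsilon$ is a ring map and $\epsilon\wedge\epsilon=\epsilon\circ(1\wedge\epsilon)$.
\end{proof}

\subsection{Unipotent objects}
Fix $q\ge1$. For $S$ smooth, let $\sU_q(S)\subset\SH(S)$ consist of the effective $q$-local objects whose slices are, on each component of $S$, pulled back from slices over $k$. Let $P_q$ be the localization of motivic spaces at the projections $\G_m^{\wedge q}\times S\to S$. For a space $B$, we define $\SH(B)$ and $\sU_q(B)$ as limits over the smooth schemes mapping to $B$, and put $\Gamma(B,\sE)=\Map(\one,\sE|_B)$.

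\begin{lem}\label{lem:unip}
The categories $\sU_q(S)$ form a sheaf, and $B\mapsto\sU_q(B)$ inverts $P_q$-equivalences.
\end{lem}

\begin{proof}
Pull-back from $k$ preserves $j$-effective objects, and also $j$-local objects by adjunction with $p_\sharp$. So every pull-back preserves $\sU_q$ and the slice filtrations of its objects. If $G,G'$ are $j$-slices over $k$, then $\Map(G_S,G'_S)=\Map([S]\wedge G,G')$ is homotopy invariant and birational in $S$, by (A). The same is then true of the groupoid of $j$-slices pulled back from $k$. A birational presheaf is a sheaf, so $\sU_q$ is a sheaf.

Let $\pi$ be the projection to $S$ from $\A^1\times S$ or from $\G_m^{\wedge q}\times S$. The functor $\pi^*$ is fully faithful on $\sU_q$, because there are no maps from a $q$-effective to a $q$-local object. Its image is therefore closed under extensions. The image contains the slices of every object, since a homotopy invariant birational presheaf inverts $\pi$. Hence $\pi^*$ is an equivalence.
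\end{proof}

\begin{lem}\label{lem:Pq}
For a connected commutative monoid $X$, we have $P_qX=\Omega^\infty L_qB^\infty X$.
\end{lem}

\begin{proof}
The functor $P_q$ preserves finite products and connectedness. By (E), $P_qX=\Omega^\infty G$ for a $1$-connective $S^1$-spectrum $G$. The spectrum $\Omega^q_{\G_m}G$ is connective with trivial underlying space, so $G$ is $q$-local. For any $q$-local $G'$, the space $\Omega^\infty G'$ is $P_q$-local. Comparing monoid maps into it gives $\Map(G,G')=\Map(B^\infty X,G')$.
\end{proof}

\section{Scanning}
\subsection{Local structures}
\begin{defin}
A \emph{local structure} $\Phi$ consists of pointed sets $\Phi^N(S,U)$, for $N\ge0$, $S$ smooth and $U$ \'etale over $\A^N_S$. Each section $\phi$ has a \emph{support} $Z(\phi)\subset U$, a closed subscheme that is quasi-finite over $S$. We require:
\begin{enumerate}
\item $\Phi^N$ is a sheaf in $U$, and is functorial for base change in $S$ and for translations of $\A^N_S$. It is unchanged if $S$ is replaced by an \'etale $S$-scheme through which $U\to S$ factors.
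\item Supports commute with these operations, and $Z(\phi)=\emptyset$ only for the base point, which has empty support.
\item There are suspension maps $\Phi^N(S,U)\to\Phi^{N+1}(S,U\times\A^1)$, compatible with (1), which take the support $Z$ to $Z\times0$.
\end{enumerate}
\end{defin}

Let $\Gamma^N\Phi(S)\subset\Phi^N(S,\A^N_S)$ consist of the sections whose support is finite over $S$. Let $J^N\Phi$ be the sheaf of germs along the zero section. Suspending and then translating in the last coordinate makes the $J^N\Phi$ into a $T$-spectrum $K(\Phi)$. Sending $(\phi,u)$ to the germ of $\phi$ at $u$, translated to the origin, defines a map
\[
\Gamma^N\Phi\wedge(\P^1)^{\wedge N}\to J^N\Phi .
\]
For a finite pointed set $I$, the sheaves $\Phi\wedge I$ form a local structure. Let $G(\Phi)$ be the $S^1$-spectrum of the $\Gamma$-sheaf $I\mapsto\colim_N\Gamma^N(\Phi\wedge I)$. We obtain the scanning map
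\[
\scan:G(\Phi)\to\omega^\infty K(\Phi).
\]

Let $S$ be henselian local. For a closed point $p$ of the closed fiber of $\A^N_S$, let $\Phi^N_p$ be the set of germs at $p$. The support of such a germ is finite over $S$, so the germ extends by the base point to $\A^N_S$. Thus $\Gamma^N\Phi(S)$ is the restricted product of the $\Phi^N_p$, and we have the stalks
\begin{equation}\label{eq:stalk}
G(\Phi)(S)=\colim_N\bigoplus_p\Sigma^\infty\Phi^N_p,\qquad J^N\Phi(S)=\Phi^N_0.
\end{equation}

This section is devoted to the following result.

\begin{thm}\label{thm:scan}
For every local structure, the scanning map is a slice equivalence.
\end{thm}

\subsection{Unramified supports}
Let $X$ be a pointed sheaf. Let $\Conf^N(X)$ be the sheaf of pairs $(S',x)$, where $S'\subset\A^N_S$ is finite \'etale over $S$ and $x\in X(S')$; components labeled by the base point may be deleted. Let $F(X)$ be the spectrum of the $\Gamma$-sheaf $I\mapsto\colim_N\Conf^N(X\wedge I)$. The collapse map
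\[
S_+\wedge(\P^1)^{\wedge N}\to\A^N_S/(\A^N_S\setminus S')=T^N\wedge S'_+
\]
gives a map $F(X)\to\omega^\infty\Sigma^\infty X$. Call its cone $D(X)$.

The stalks of $F(X)$ are $\colim_N\bigoplus_{S'}\Sigma^\infty X(S')$, the sum being over the connected $S'$, which are henselian local. So $F$, applied levelwise to simplicial sheaves, preserves local equivalences and homotopy colimits. It clearly preserves $\A^1$-homotopies. Thus $D$ extends to a colimit-preserving functor on $S^1$-spectra.

\begin{lem}\label{lem:Deff} If $X$ is $q$-effective, so is $D(X)$.\end{lem}

\begin{proof}
By (C) it is enough to treat $F(X)$, and we may take $X=V/V^0$ with $V=\A^q\times Y$, $V^0=(\A^q\setminus0)\times Y$ and $Y$ affine. For each $I$ and $N$, the inclusion $\Conf^N(V^0_+\wedge I)\subset\Conf^N(V_+\wedge I)$ is an open immersion of smooth schemes with complement of codimension $\ge q$. Apply (A).
\end{proof}

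Let $X^N(\Phi)\subset\Gamma^N\Phi$ consist of the sections whose support is a subscheme of the zero section. Put $X(\Phi)=\colim_NX^N(\Phi)$.

\begin{lem}\label{lem:unram}
If all supports of $\Phi$ are unramified over the base, then the cone of the scanning map is $D(X(\Phi))$.
\end{lem}

\begin{proof}
Write $X^N=X^N(\Phi)$. Translating the labels gives maps
\[
\Conf^N(X^N\wedge I)\to\Gamma^N(\Phi\wedge I),\qquad T^N\wedge X^N\to J^N\Phi,
\]
compatible with suspension and scanning. Over a henselian local $S$, each component $Z$ of a support is a closed subscheme of a unique connected finite \'etale $S$-scheme $S'$. For either map, a preimage amounts to a lift of the $N$ coordinate functions from $Z$ to $S'$, for each $Z$. So both maps have affine fibers. Now let $N\to\infty$.
\end{proof}

\subsection{The Hilbert--Samuel filtration}
Let $Z\to S$ be quasi-finite. The \emph{type} of a point of $Z$ is the function $j\mapsto\dim A/\mathfrak m^{j+1}$, where $(A,\mathfrak m)$ is the local ring of the geometric fiber. Its values are the ranks of the sheaves of principal parts $P^j_{Z/S}$, so it is upper semi-continuous. Only finitely many types lie below a given one. We may therefore list the types as $H_1,H_2,\dots$ so that the points of types $H_1,\dots,H_m$ form an open subset for each $m$. Here $H_1$ is the constant function $1$.

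Inside this open subset, let $Z_m$ be the closed subscheme defined by the condition that each $P^j_{Z/S}$ be locally free of rank $H_m(j)$. It is cut out by Fitting ideals, so it commutes with base change and \'etale localization.

\begin{lem} The scheme $Z_m$ is unramified over $S$.\end{lem}

\begin{proof}
Let $\delta:A\to A/\mathfrak m$ be a derivation tangent to a geometric fiber of $Z_m$, and suppose that $\mathfrak m^e\ne0=\mathfrak m^{e+1}$. Let $I\subset A[\varepsilon]$ be the ideal generated by the $a-\varepsilon\delta(a)$, $a\in\mathfrak m$. Then $A[\varepsilon]/I^{e+1}$ is free of rank $\dim A$ over the dual numbers, so $I^{e+1}=0$. Hence $(e+1)\delta(a)a^e=0$ for all $a\in\mathfrak m$. In characteristic zero, $a^e\ne0$ for general $a$. Thus $\delta=0$.
\end{proof}

Let $\Phi_{\le m}\subset\Phi$ consist of the sections whose supports have only the types $H_1,\dots,H_m$. The quotient $\Phi_m=\Phi_{\le m}/\Phi_{\le m-1}$ is a local structure with supports $Z_m$. By \eqref{eq:stalk}, both $G$ and $K$ turn this filtration into an exhaustive filtration with the corresponding quotients. With Lemma~\ref{lem:unram}, we obtain

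\begin{lem}\label{lem:filt}
The cone of the scanning map of $\Phi$ has a natural exhaustive filtration with graded pieces $D(X(\Phi_m))$, $m\ge1$.
\end{lem}

\subsection{Proof of Theorem~\ref{thm:scan}}
By Lemma~\ref{lem:filt}, it suffices to show that $D(X)$ is $q$-effective for all $X$ and $q$. We do this by applying the same lemma to framed correspondences, and we need two further lemmas.

For $Y$ smooth, let $\Phi_Y^N(S,U)$ be the set of maps of sheaves $U\to T^N\wedge Y_+$ whose zero scheme is quasi-finite over $S$. A section is a germ, along its zero scheme, of a map $f:U\to\A^N$ together with a map $U\to Y$. We take the zero scheme as the support.

\begin{lem}\label{lem:framed} The scanning map of $\Phi_Y$ is an equivalence.\end{lem}

\begin{proof}
By (D), it is enough to show that evaluation $J^N\Phi_Y\to T^N\wedge Y_+$ is an equivalence. Scaling the source retracts the germs of maps $(\A^N,0)\to Y$ onto $Y$, and the germs $f$ with $f(0)\ne0$ onto $\A^N\setminus0$. It remains to contract the sheaf $V$ of germs $f$ whose zero scheme is quasi-finite along the zero section.

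Let $V_r$ be defined by the condition $\mathfrak m^r\subset(f)$ on all geometric fibers. By Nakayama's lemma, the linear homotopy from $f$ to its Taylor polynomial of degree $r$ stays in $V_r$. For such a polynomial, use the homotopies of Lemma~\ref{lem:contract} with $w=(u_1^{r+1},\dots,u_N^{r+1})$. The first stays in $V_r$, and each $\lambda f+w$ is a finite map of degree $(r+1)^N$.
\end{proof}

Put $X_m=X((\Phi_{\pt})_m)$. Scaling the source again gives $X((\Phi_Y)_m)\simeq X_m\wedge Y_+$. The space $X_1$ is the sheaf of \'etale germs fixing the origin, with a base point added, so it has $S^0$ as a retract.

\begin{lem}\label{lem:oneeff} For $m\ge2$, the suspension $S^1$-spectrum of $X_m$ is $1$-effective.\end{lem}

\begin{proof}
Fix $N$. Let $X'$ be the sheaf of sections of $(\Phi^N_{\pt})_m$ on $\A^N_S$ whose support $Z$ maps to $S$ by a closed immersion. Translation gives a map $\A^N_+\wedge X^N_m\to X'$ with affine fibers. So we must show that $\Map(X',G)=0$ for every $1$-local $S^1$-spectrum $G$.

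We have $X'=\colim S/(S\setminus Z)$, the colimit running over the affine $S$ with a germ $f$ as above. Hence $\Map(X',G)=\lim G^Z(S)$, where $G^Z$ denotes sections with support in $Z$. Let $S^+$ be the henselization of $S\times\A^N$ along $Z\times0$, and let $c$ be the coordinate on $\A^N$. Over $S^+$, the type $H_m$ locus of $f-c$ has an open and closed part $Z^+$ which is finite over $S^+$ and restricts to $Z$ over $Z\times0$. By Nakayama's lemma, $Z^+\to S^+$ is a closed immersion. Thus $f-c$ defines a section of $X'$ over $S^+$, functorially in $(S,f)$. We obtain maps
\[
\Map(X',G)\to\lim G^{Z^+}(S^+)\to\lim G^Z(S^h_Z)=\Map(X',G),
\]
whose composite is the identity. As $m\ge2$, the subscheme $Z^+$ consists of critical values of $f$, so it is nowhere dense by generic smoothness. By (A), the middle term vanishes.
\end{proof}

Lemmas~\ref{lem:filt} and \ref{lem:framed} give a filtration of the zero object with graded pieces $D(X_m\wedge Y_+)$. It is natural in $Y$, so by taking colimits we may replace $Y_+$ by any pointed space $X$. Hence $D(X)$, a retract of $D(X_1\wedge X)$, lies in the localizing subcategory generated by the $D(X_m\wedge X)$ with $m\ge2$.

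Let $\mathcal A_q$ be the localizing subcategory generated by the $D(X)$ with $X$ $q$-effective. By Lemma~\ref{lem:oneeff}, we have just shown that $\mathcal A_q\subset\mathcal A_{q+1}$. By Lemma~\ref{lem:Deff}, the objects of $\mathcal A_q$ are $q$-effective. So every $D(X)$ is $q$-effective for all $q$, and Theorem~\ref{thm:scan} follows.\qed

\section{Germs of singular curves}
\subsection{The space of germs}
A \emph{curve} over $S$ is a flat, separated, finitely presented $S$-scheme whose geometric fibers are reduced of pure dimension one. An \emph{$n$-chain} is a sequence $X_0\to\dots\to X_n$ of curves and finite, fiberwise birational maps. Its \emph{singular locus} $\Sigma$ is that of $X_n\to S$, with the scheme structure given by the first Fitting ideal of $\Omega_{X_n/S}$. The maps of the chain are isomorphisms away from $\Sigma$. By a \emph{germ} along a closed subscheme we mean the henselization along it.

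\begin{defin}
Let $\sG_n$ be the Nisnevich stack of germs of $n$-chains along their singular locus $\Sigma$, where $\Sigma$ is finite over the base. Omitting and repeating terms makes $\sG_\bullet$ a simplicial object; after omitting $X_n$, we pass to the germ along the singular locus of $X_{n-1}$. Let $\sG$ be the realization.
\end{defin}

Disjoint union makes $\sG$ a commutative monoid, whose unit is the empty germ $\emptyset$. Over a field, normalization is a $1$-simplex joining a given germ to $\emptyset$. So $\sG$ is connected, by (E).

\begin{thm}\label{thm:germs}
There is a pointed map $\sG\to BW$ which is a $P_q$-equivalence for every $q$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:germs}}
By Lemma~\ref{lem:Pq}, it suffices to construct a slice equivalence $B^\infty\sG\to S^1\wedge\omega^\infty\MT$. We consider chains with a function $t:X_n\to\A^1_S$ that is quasi-finite, and form three simplicial commutative monoids:
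\begin{itemize}
\item $\sG'_n$, the germs along $\Sigma$;
\item $Y_n$, the germs along $\{t=0\}$;
\item $Y'_n$, the germs along $\Sigma\cap\{t=0\}$.
\end{itemize}
In each case the indicated subscheme is the support, and is required to be finite over the base. Let $Y^\sm\subset Y_0$ consist of the smooth germs. On stalks we have $Y_n=Y^\sm\times Y'_n$. So, dropping the index for realizations, there is a cofiber sequence
\begin{equation}\label{eq:cofib}
B^\infty Y^\sm\to B^\infty Y\to B^\infty Y'.
\end{equation}

\begin{lem}\label{lem:Y}
(1) The map $\sG'_n\to\sG_n$ is an equivalence.

(2) The degree of $t$ gives an equivalence $Y\to\mathbb N$.
\end{lem}

\begin{proof}
(1) Locally on the base, a germ has a quasi-finite function $t_0$. Composing it with a monic polynomial, we may assume that it vanishes on $\Sigma$. Let $V_r$ consist of the functions $t$ with ramification index $\le r$ on each branch at each geometric point of $\Sigma$. Apply Lemma~\ref{lem:contract} with $w=t_0^{r+1}$.

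(2) Locally on $S$, a section of $Y_n$ of degree $d$ is a chain of finite flat algebras of rank $d$ over the henselization $\sO\{t\}$ of $\sO_S[t]$ along $t=0$. They are generically \'etale on each fiber. Add the datum of a function $z$ on $X_n$ whose characteristic polynomial $\chi$ has fiberwise non-zero discriminant. Locally there is such a function $z_0$. The sheaf of choices is contractible by Lemma~\ref{lem:contract}: let $V_r$ be where the discriminant vanishes to order $\le r$, and take $w=t^{r+1}z_0$.

The pairs $(X,z)$ with a given $\chi$ form a category with the terminal object $\Spec\sO\{t\}[z]/(\chi)$. So the degree $d$ part of $Y$ is equivalent to the sheaf of monic polynomials of degree $d$ with fiberwise non-zero discriminant. This is contractible by Lemma~\ref{lem:contract} again, using the scaling of the roots and the coefficients of $w=\prod_{i=1}^d(z-it^{r+1})$.
\end{proof}

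Each of the monoids $\sG'_n$, $Y'_n$, $Y^\sm$ comes from a local structure. For $\sG'_n$, take the sheaf of chains with a function $t$ in which $X_n$ is a closed subscheme of $U$, and collapse those with empty support to the base point. Call this structure $\Phi$, and define $\Phi'$ and $\Phi^\sm$ in the same way from $Y'_n$ and $Y^\sm$. Forgetting the embeddings gives equivalences
\[
G(\Phi)\simeq B^\infty\sG'_n,\qquad G(\Phi')\simeq B^\infty Y'_n,\qquad G(\Phi^\sm)\simeq B^\infty Y^\sm .
\]
Indeed, on the $\Gamma$-sheaves the fibers are the sheaves of embeddings of a germ in $\A^\infty$. These are contractible by Lemma~\ref{lem:contract}, with $V_r$ the embeddings in $\A^r$ and $w$ a fixed embedding placed in later coordinates.

Given a germ in $\sG'_n$ and $a\in\P^1$, take its germ along $\Sigma\cap\{t=a\}$, with the function $t-a$. This defines an additive map $\sG'_n\wedge\P^1\to Y'_n$, which is simplicial in $n$.

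\begin{lem}\label{lem:loop}
The map $B^\infty\sG'_n\to\Omega_{\P^1}B^\infty Y'_n$ is a slice equivalence.
\end{lem}

\begin{proof}
The same formula defines maps $J^N\Phi\wedge\P^1\to J^N\Phi'$, compatible with scanning. By Theorem~\ref{thm:scan} and (C), it suffices to show that these are equivalences. Let $J_*\subset J^N\Phi$ be the subsheaf where $t$ vanishes on the intersection of the support with the zero section. Subtracting a constant from $t$ gives maps $J_*\wedge\A^1_+\to J^N\Phi$ and $J_*\wedge T\to J^N\Phi'$, and both have affine fibers. They identify our map with the equivalence $J_*\wedge\P^1\to J_*\wedge T$.
\end{proof}

\begin{lem}\label{lem:MT} We have $K(\Phi^\sm)\simeq T\wedge\MT$.\end{lem}

\begin{proof}
Define $\bar J^N$ like $J^N\Phi^\sm$, but allow any function $t$. The total space of $\sO^N/\gamma$ parametrizes the affine lines in $\A^N$. Giving these constant functions, we get maps of spectra
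\[
\Th(\sO^N/\gamma)\wedge T\to\bar J^N\leftarrow J^N\Phi^\sm .
\]
Cover each of the three sheaves by the pointed subsheaves where the coordinate $u_i$ is \'etale on the curve along the support. On such a subsheaf the curve is the graph of some $g\in\sO\{u_i\}^{N-1}$. The corresponding part of $\bar J^N$ is the sheaf of all $(g,t)$, modulo those with $(g(0),t(0))\ne0$. Linear homotopies retract $g$ to its affine part and $t$ to its constant term. In $J^N\Phi^\sm$ we impose that $t$ be fiberwise non-zero, and such $t$ form a contractible sheaf by Lemma~\ref{lem:contract}, with $w=u_i^{r+1}$. So both maps are equivalences on each member of the cover. The same argument applies to the intersections, which are defined by conditions on $g'(0)$.
\end{proof}

By Lemma~\ref{lem:Y}(2), $B^\infty Y$ is the constant sheaf $\Z$, so $\Omega_{\P^1}B^\infty Y=0$. Combining \eqref{eq:cofib} with the three lemmas, Theorem~\ref{thm:scan} and (C), we obtain slice equivalences
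\[
B^\infty\sG\simeq B^\infty\sG'\to\Omega_{\P^1}B^\infty Y'\simeq S^1\wedge\Omega_{\P^1}B^\infty Y^\sm\to S^1\wedge\omega^\infty\MT .
\]
This proves Theorem~\ref{thm:germs}.\qed

\section{Gluing curves}
\subsection{Curves with prescribed germs}
Let $A$ be a finite \'etale subscheme of the smooth locus of a curve. A \emph{coordinate} along $A$ is a generator of the ideal of $A$ in the henselization along $A$. Passing from a coordinate to its tangent vector is a map with affine fibers, and we use the two notions interchangeably. All our proper curves carry a marked smooth point $x$ with a coordinate.

Let $\sC_n$ be the sheaf of $n$-chains of proper curves with geometrically integral fibers, with $x$ in the smooth locus of the last term. Thus $\sC_\bullet$ is the nerve of the category of such curves and finite birational maps. Let $\sC$ be its realization. Taking germs gives a simplicial map $\sC_\bullet\to\sG_\bullet$.

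For $b\in\sG_0(S)$, let $\sC_b$ be the fiber over $b$. It classifies the curves with an identification of their germ with $b$. By Nisnevich patching, the fiber over a chain $b_0\to\dots\to b_n$ is $\sC_{b_n}$.

Let $\sM(A)=\coprod_g\sM_g(A)$ classify the smooth, geometrically connected proper curves with a further embedding of the finite \'etale scheme $A$, disjoint from $x$, and a coordinate along it. Put $\sM=\sM(\emptyset)=\sC_\emptyset$. If $A$ consists of $n-1$ rational points, then $\sM_g(A)\simeq M^n_g$. If $b$ is a germ over a field, normalization gives
\begin{equation}\label{eq:fiber}
\sC_b\cong\sM(A),
\end{equation}
where $A$ is the scheme of branches of $b$.

Let $\nu$ be the germ $uv=s$ over the $s$-line. Let $\sC_{b,\nu}$ be the functor over $S\times\A^1$ of proper curves whose germ is identified with $b\amalg\nu$, and in which the complement of the support of $b$ has geometrically connected fibers. Over $s\ne0$ it is $\sC_b\times\G_m$.

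\begin{lem}\label{lem:lift}
The functors $\sC_b$ and $\sC_{b,\nu}$ satisfy the hypotheses of Lemma~\ref{lem:Kan}. Moreover, $\sC_b$ has sections locally on $S$.
\end{lem}

\begin{proof}
The functors preserve filtered colimits. Flat schemes and their henselian local rings patch along pairs of surjections, which gives the condition on fiber products. It remains to lift a curve along a surjection $\Lambda\to\Lambda/I$ of henselian local algebras, and we may assume that $\Lambda$ is excellent.

Consider first a square-zero extension, and let $i:\Sigma\to C$ be the singular locus. The local liftings of $C$ with the prescribed germ form a gerbe on the Nisnevich site of $C$. Its band is the kernel of the surjection $\mathcal T\to i_*i^{-1}\mathcal T$, for a coherent sheaf $\mathcal T$ of vector fields. We have $H^2(C,\mathcal T)=0$, and $H^1(\Sigma,i^{-1}\mathcal T)=0$ because $\Sigma$ is a finite sum of henselian local schemes. So the gerbe is trivial.

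We thus obtain a formal lifting, and by Grothendieck's existence theorem a curve over the $I$-adic completion $\hat\Lambda$. Apply Artin--Popescu approximation \cite[Tag 0AH5]{Stacks} in its henselian local rings at the points of $\Sigma$. This replaces the formal map to the prescribed germ by an actual one that agrees with it modulo $I$. By flatness the new map is an isomorphism of germs. The point $x$ and its coordinate lift as well. A second approximation, for $\Lambda\to\hat\Lambda$, descends these data to $\Lambda$.

The connectedness condition persists. Suppose that a geometric fiber is a union of two curves meeting only on the support of $b$. Their specializations meet at a point of the closed fiber outside this support. There the family is smooth or is $uv=s$, so the two curves already met outside the support, which is a contradiction.

Finally, over a field $\sM_0(A)$ has a rational point. By \eqref{eq:fiber} so does $\sC_b$, and such points lift to the henselian local rings of $S$.
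\end{proof}

\subsection{The gluing maps}
By Lemmas~\ref{lem:Kan} and \ref{lem:lift}, the fiber of $[\sC_{b,\nu}]$ at $s=0$ is $[\sC_{b,\nu}|_{s=0}]$. Specialization maps it to $[\sC_b]$. Given $r\in\sM(\pt)$ and $c\in\sC_b$, join the marked point of $c$ to the second point of $r$. The two coordinates identify the resulting node with $uv=0$. We obtain the gluing map
\[
\mu:[\sM(\pt)]\wedge[\sC_b]\to[\sC_b].
\]

The construction applies equally to curves with further marked points or divisors in the smooth locus, and to several nodes, indexed by a finite \'etale scheme. Call a nodal curve \emph{framed} if its nodes are identified with $uv=0$. A connected framed curve $Q$ over $S$, with markings $A$, thus defines a map $\langle Q\rangle:\one\to[\sM(A)]$ over $S$. Lemma~\ref{lem:sp} gives two rules.
\begin{enumerate}
\item[(G1)] Gluing at several nodes may be done at once, or successively in any order. It commutes with base change, with forgetting markings and with partial normalization of $b$.
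\item[(G2)] Suppose that a family over $S\times\A^1$ acquires nodes at $s=0$, with local equations $uv=s$. Then gluing the fiber at $s=0$ gives the fiber at $s=1$.
\end{enumerate}
For example, blow up a marked point in the fiber $s=0$ of a constant family. Rule (G2) then shows that gluing on $(\P^1;0,\infty)$ is the identity.

Fix $E\in\sM_1(\pt)(k)$ and put $\sigma=\mu(E,-)$. Let $R_b$, $R(A)$ and $R$ be the colimits of $[\sC_b]$, $[\sM(A)]$ and $[\sM]$ along $\sigma$. If $A$ consists of $n-1$ rational points, then $R(A)$ is a sum, indexed by $\Z$, of copies of
\[
M_{\infty,n}=\colim_g[M^n_g].
\]

\begin{remk}
These are Levine's gluing maps \cite[\S8.2]{Tub}, viewed in $\SH(k)$. Let $i:D\to X$ be a smooth divisor with complement $j$. The value of a $T$-spectrum $G$ on his punctured tubular neighborhood maps naturally to $\Gamma(D,i^*j_*G)$. This is an equivalence, as both are cones of $G^D(X)\to G(D)$ \cite[\S3.1]{Tub}. If $D$ has an equation $s$, then $i^*j_*G=i^*G\wedge J_0$, compatibly with deformation to the normal bundle. So his exponential map, evaluated on the normal vector $ds=1$, is $\spe$. The boundary divisor of moduli acquires an equation on the $\G_m$-torsor of $\sO(D)$, and the exponential map is natural for this smooth pull-back.
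\end{remk}

Let $K\supset k$ be a field. Let $\sN(A)$ be the stack over $K$ of connected nodal curves, with $x$ and $A$ marked by tangent vectors. It is smooth, and the smooth curves are dense in it. So $s_0[\sM(A)]=s_0[\sN(A)]$ by (A), and each $K$-point $Q$ of $\sN(A)$ has a class $\cl(Q):\one\to s_0[\sM(A)]$. By Lemma~\ref{lem:sp}(1),(2), gluing becomes the usual joining of nodal curves after mapping to $\sN(A)$. In particular, $\cl(Q)$ is the image of $\langle Q\rangle$ when $Q$ is framed.

\begin{lem}\label{lem:standard}
(1) Consider the curves of genus $g$ with markings $A$ obtained from a nodal curve of genus $0$ by identifying pairs of points. They all have the same class, which we call \emph{standard}. The class of $E$ is standard, and joining curves with standard class gives a curve with standard class.

(2) The map induced on any slice by attaching a fixed framed curve $Q$ at marked points depends only on $\cl(Q)$.

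(3) Let $p:V\to\Spec K$ be smooth, and let $B$ be finite \'etale over $V$. Let $\sE\to[\sM(B)]$ be a map over $V$, with $\sE$ $q$-effective. Then attaching two framed curves of genus $0$ over $V$, with the same markings, gives the same map on $s_qp_\sharp\sE$.
\end{lem}

\begin{proof}
(1) For any $B$, the stack $\sN_0(B)$ is rational up to translations of $\A^1$, so its points all have the same class. This reduces us to curves whose normalization is $\P^1$. The pairs of points, the marked points and their tangent vectors are then parametrized by an open subset of $\Sym^g(\Sym^2\A^1)$ times an affine space, which is rational. The space $M_1^2$ is rational by the Weierstrass equation, so $E$ has the class of a nodal cubic. The last assertion holds because joining is a morphism of stacks.

(2) By (G1), attaching $Q$ factors through smashing with $\langle Q\rangle$. If $\cl(Q)=\cl(Q')$, then $\langle Q\rangle-\langle Q'\rangle$ factors through a $1$-effective object. Smashing with such a map takes $f_q$ to $f_{q+1}$.

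(3) The difference $\langle Q\rangle-\langle Q'\rangle$ factors through the fiber of $[\sM_0(B')]\to\one$, where $B'$ is the set of markings. This fiber is $1$-effective over $V$ by (B) and the proof of (1). Its smash product with $\sE$ is therefore $(q+1)$-effective.
\end{proof}

\subsection{Plane models}\label{sec:plane}
Give $y_1,y_2$ the weights $m$, $m+1$. Let $\mathbf A_m$ be the affine space of polynomials
\[
\chi=y_2^m-y_1^{m+1}+(\text{terms of lower weight}).
\]
Each $\chi$ defines a geometrically integral affine curve. Adding one smooth point $x$, with coordinate $y_1/y_2$, completes it to a proper curve $C_\chi$ of arithmetic genus $m(m-1)/2$.

Take $C\in\sC_0(S)$ with coordinate $u$. A \emph{plane model} of $C$ is a pair of functions $y_1=u^{-m}+\dotsb$ and $y_2=u^{-m-1}+\dotsb$ that are regular away from $x$. The characteristic polynomial $\chi$ of $y_2$ over $\sO_S[y_1]$ lies in $\mathbf A_m$. We get a finite birational map $C\to C_\chi$, which is an isomorphism near $x$.

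\begin{prop}\label{prop:contract} The space $\sC$ is contractible.\end{prop}

\begin{proof}
Let $\sC^{(m)}$ be the realization of the category of curves with a plane model. Its objects with given $\chi$ and $u$ have the terminal object $C_\chi$. The pairs $(\chi,u)$ map to $\mathbf A_m$ with affine fibers, so $\sC^{(m)}$ is contractible.

Let $\sC_{\le g}$ be the realization of the subcategory of curves of arithmetic genus $\le g$. If $m\ge2g$, then $H^1(C,\sO((m-1)x))=0$ for these curves. So the choice of a plane model of the last term of a chain has affine fibers. Hence $\sC_{\le g}\to\sC_{\le m(m-1)/2}$ factors through $\sC^{(m)}$ up to equivalence, for $m$ large. The colimit over $g$ is therefore contractible.
\end{proof}

\section{Boundary components}
\subsection{Forgetting boundary components}
The following result takes the place of Harer's theorem on the number of boundary circles.

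\begin{thm}\label{thm:boundary}
Let $K\supset k$ be a field and $A$ a finite \'etale $K$-scheme. The map $f:R(A)\to R$ that forgets $A$ is a slice equivalence in $\SH(K)$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:boundary}}
We show by induction on $q$, for all $K$ and $A$ at once, that the fiber of $f$ is $q$-effective. This is clear for $q=0$. Assume it for $q$. Then the fiber of $R(A\amalg B)\to R(B)$ is also $q$-effective, for every $B$.

Fix a compact object $P\in\SH(K)$. For a sheaf $\sD$ of marked curves, put $h(\sD)=\Hom(P,s_q[\sD])$, and let $h_\infty(\sD)$ be the colimit along $\sigma$. Let $\iota$ attach at $x$ a fixed smooth curve of genus $0$, which carries the new point $x$ and a copy of $A$. By Lemma~\ref{lem:standard}, we have $f\iota=1$ and $\iota\sigma=\sigma\iota$ on the groups $h$. So $f$ is split surjective on $h_\infty$, its kernel is $\Hom(P,s_q(\text{fiber of }f))$, and $\pi=1-\iota f$ projects onto this kernel. The same holds for curves with further markings. We must show that an element $\xi\in h(\sM_g(A))$ with $f\xi=0$ is killed by a power of $\sigma$.

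The idea is to move a divisor in a pencil, from a position near $x$ to one that meets $A$. Let $\sD_m(A)$ classify the curves in $\sM(A)$ with an effective divisor $D$ of degree $m$, disjoint from $x$ and $A$. Let $\sD^0_m(A)$ classify those with $D$ \'etale, together with a coordinate along $D$ and an embedding $z:D\to\G_m$. It lies over the scheme $V_m$ of finite \'etale subschemes of $\G_m$ of degree $m$, with fibers $\sM(A\amalg D)$.

\begin{lem}\label{lem:divisor}
The map $h_\infty(\sD^0_m(A))\to h_\infty(\sD_m(A))$ is bijective on the kernels of $f$. This remains true if $V_m$ is replaced by a dense open subscheme.
\end{lem}

\begin{proof}
Let $\sV$ be the stack of tuples $(D,L,z,\omega)$, where $D$ is a finite curvilinear scheme of length $m$, $L$ is a line bundle on $D$, $z\in\Gamma(D,\sO)$ and $\omega\in\Gamma(D,L)$. It is smooth, because finite local complete intersections are unobstructed. The locus where $D$ is \'etale, $\omega$ is a generator and $z$ embeds $D$ in $\G_m$ is $V_m$, and it is dense.

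Adding the choice of $z$ and of $\omega\in\Gamma(D,\Omega_C|_D)$ replaces $\sD_m(A)$ by a vector bundle over it. Taking $L=\Omega_C|_D$, this bundle maps to $\sV$, and its part over $V_m$ is equivalent to $\sD^0_m(A)$. Form the stabilized suspension spectra relative to $\sV$, with and without $A$, and let $\sE$ be the fiber of $f$ between them. Lemma~\ref{lem:Kan} applies here, since embeddings of $D$ in a smooth curve are unobstructed.

Over a field-valued point of $\sV$, our curves are those with an embedding of $D$ and an isomorphism $L\cong\Omega_C|_D$. Up to affine fibers, this is a point of $\sM(A\amalg D_{\rm red})$ together with a point of a torus, which records a second tangent vector at each non-reduced point of $D$. The identification commutes with $\sigma$ and $f$. So $\sE$ is $q$-effective, by the induction hypothesis and (B). By (A), restriction to a dense open subset of $\sV$ does not change $s_qp_\sharp\sE$.
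\end{proof}

Take $m\ge2g+2\deg A$ and put $m'=m-\deg A$. We define two gluing maps. The first, $\gamma:[\sM(A)]\to[\sD^0_m(A)]$, attaches a line $\P^1$ to $x$ at $\infty$. Its origin is the new $x$, and $D=\mu_m\subset\G_m$. The second, $\beta:[\sD_{m'}(A)]\to[\sD_m(A)]$, attaches $\P^1_A$ to $A$ at $\infty$. Its zero section is the new $A$, and its section $1$ is added to the divisor. By (G1), $\gamma$ commutes with $f$ and $\beta$ commutes with $\sigma$.

\begin{lem}\label{lem:pencil}
As a map $[\sM_g(A)]\to[\sD_m(A)]$, $\gamma$ factors through $\beta$.
\end{lem}

\begin{proof}
Choose a function $y$ on $C\setminus x$ with a pole of order $m$ at $x$ and simple zeros along $A$, whose leading terms are those given by the tangent vectors. By Riemann--Roch this choice has affine fibers. We may take $u=y^{-1/m}$ and $y$ as the coordinates at $x$ and $A$. Let $a$ be the map to $\sD_m(A)$ given by the divisor $\{y=1\}$.

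Blow up $C\times\A^1$ at $(x,0)$, and let $s$ be the parameter. Put $w=u/s$, so that the node has the equation $u\cdot w^{-1}=s$. Mark the point $w=0$ with the coordinate $w$, and take the closure of the divisor $\{s^my=1\}$. On the exceptional line this divisor is $\{w^m=1\}$. By (G2), $\gamma=a$.

Now blow up $C\times\A^1$ along $A\times0$. Put $w=y/s$, mark $\{w=0\}$ with the coordinate $w$, and take the strict transform of $\{y=s\}$. At $s=0$ this divisor consists of $\{w=1\}$ on the exceptional lines and of $D'=\{y=0\}-A$ on $C$. By (G2), $a$ is $\beta$ applied to $(C,D')$.
\end{proof}

We can now finish the induction. By Lemma~\ref{lem:pencil}, $\gamma\xi=\beta\eta'$ for some $\eta'\in h(\sD_{m'}(A))$. The map $\beta\iota$ attaches a curve of genus $0$ at $x$, so by Lemma~\ref{lem:standard} it factors through $\iota$ on the groups $h$. Hence $\pi\beta=\pi\beta\pi$. Since $f\gamma\xi=0$, we get
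\[
\gamma\xi=\pi\gamma\xi=\pi\beta(\pi\eta').
\]

Fix an embedding $A\to\G_m$, and shrink $V_{m'}$ to the open set $V$ of subschemes disjoint from it. Then $\beta$ lifts to a map $[\sD^0_{m'}(A)]\to[\sD^0_m(A)]$. By Lemma~\ref{lem:divisor}, $\pi\eta'$ is stably the image of an element $\eta$ of the kernel of $f$ on $h_\infty(\sD^0_{m'}(A))$. The fiber of $f$ is $q$-effective over $V$, and $f_q$ commutes with colimits. So we can represent $\eta$, at a finite stage, by an element that comes from the $q$-effective cover of $[\sD^0_{m'}(A)]$ \emph{relative to $V$}. The injectivity in Lemma~\ref{lem:divisor} now gives, for large $n$ and a representative $\eta$ of this kind,
\[
\sigma^n\gamma\xi=\pi\beta\eta=\beta\eta-\iota f\beta\eta\quad\text{in }h(\sD^0_m(A)).
\]

Let $\theta:[\sD^0_m(A)]\to[\sM(A)]$ attach a single line $\P^1$ along $D$, by means of $z$, and along $x$, at $\infty$. Its origin is the new $x$. Both $\theta\beta$ and $\theta\iota f\beta$ attach, along $x\amalg A\amalg D'$, a connected framed curve of genus $0$ over $V$ that carries the new $x$ and $A$. By Lemma~\ref{lem:standard}(3) they agree on $\eta$. On the other hand, $\theta\sigma^n\gamma$ attaches at $x$ a fixed curve of genus $n+m$ with standard class. By Lemma~\ref{lem:standard}(1),(2),
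\[
\sigma^{n+m}\xi=\theta\sigma^n\gamma\xi=0.
\]
This proves Theorem~\ref{thm:boundary}.\qed

\subsection{Every curve is invertible}
\begin{cor}\label{cor:invert}
For every $c\in\sM(K)$, the map $\mu(-,c):R(\pt)\to R$ is a slice equivalence.
\end{cor}

\begin{proof}
We first show that $\sigma^n\cl(c)$ is standard for large $n$. Take $m$ so large that $\sO((m-1)x)$ separates all divisors of degree $4$ on $c$. A count of dimensions shows that a general plane model of $c$ is an immersion with only transverse double points. Thus $C_\chi$ is obtained from $c$ by identifying the pairs of a finite \'etale subscheme $B$. The nodal curves $C_\chi$ form an open subset of $\mathbf A_m$, so they all have the same class. This class is standard, as one sees by taking a plane model of $\P^1$.

By Theorem~\ref{thm:boundary}, the classes of $(c,B)$ and $\iota(c)$ in $s_0[\sM(B)]$ agree after applying a power of $\sigma$. Now identify the pairs of $B$. The first curve becomes $C_\chi$. The second becomes $c$ with a standard curve attached at $x$, whose class is $\sigma^\delta\cl(c)$ for some $\delta$. This proves the claim.

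The composite $\mu(-,c)\circ\iota$ attaches at $x$ a curve $Q\in\sN(\pt)$, namely a line with $c$ joined to it. We have $f\cl(Q)=\cl(c)$. By the claim and Theorem~\ref{thm:boundary}, $\sigma^n\cl(Q)$ is standard for large $n$. By Lemma~\ref{lem:standard}(2), $\mu(-,c)\circ\iota$ therefore acts on the groups $h_\infty$ as a power of $\sigma$, for all $q$ and $P$. This is bijective, and so is $\iota$ by Theorem~\ref{thm:boundary}.
\end{proof}

\section{The stable moduli space}
\subsection{The main theorem}
We can now identify $M_{\infty,n}$.

\begin{thm}\label{thm:main}
Let $k$ be a field of characteristic zero, and let $W=\Omega^\infty\MT$. There is a map of spaces $\alpha:\coprod_gM^1_g\to W$ with the following properties. We write $\alpha$ also for its composite with the maps $M^n_g\to M^1_g$.
\begin{enumerate}
\item In $\SH(k)$, $\alpha$ takes the gluing of curves to the addition of $W$.
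\item There is a locally constant function $W\to\Z$ whose value on $\alpha(M_g^1)$ is $g$, and whose zero locus $W_0=\Omega_0^\infty\MT$ has $H^0(W_0,\Z)=\Z$.
\item For every $n\ge1$ and every $E\in M_1^2(k)$, the maps $\alpha-g\,\alpha(E):M^n_g\to W_0$ assemble to a slice equivalence
\[
M_{\infty,n}\to[W_0].
\]
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem~\ref{thm:main}}
Consider the category of triples $(n,S,b)$, with $S$ smooth and $b\in\sG_n(S)$. Its morphisms are given by maps of schemes and simplicial operators. A \emph{system} is a family of objects $\sF_b\in\SH(S)$, with coherent maps $\phi^*\sF_b\to\sF_{b'}$ for the morphisms $(n',S',b')\to(n,S,b)$, where $\phi:S'\to S$ is the underlying map. The objects of $\SH(\sG)$ are the systems for which all these maps are equivalences.

The fibers of $\sC_\bullet\to\sG_\bullet$ give a system $[\sC/\sG]$. For $\sE\in\SH(\sG)$, adjunction gives
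\begin{equation}\label{eq:adj}
\Map([\sC/\sG],\sE)=\Gamma(\sC,\sE).
\end{equation}
The map $\mu$ is made from maps of simplicial sheaves over $\sG_\bullet$ and the natural transformation $\spe$. It is therefore a map of systems. Let $\sR$ be the colimit of $[\sC/\sG]$ along $\sigma$. Its value on a chain ending in $b$ is $R_b$.

\begin{lem}\label{lem:locconst} For every $q\ge1$, the system $L_q\sR$ lies in $\sU_q(\sG)$.\end{lem}

\begin{proof}
Take $b\in\sG_0(S)$. By Lemma~\ref{lem:lift}, locally on $S$ we can choose $c\in\sC_b(S)$. By (G1), $\mu(-,c)$ commutes with $\sigma$, so it defines a map $R(\pt)_S\to R_b$. Pull this back to a point of $S$. By Lemma~\ref{lem:Kan} and \eqref{eq:fiber}, it becomes a map $R(\pt)\to R(A)$. Its composite with $f$ is $\mu(-,\tilde c)$, where $\tilde c$ is the normalization of $c$. It is therefore a slice equivalence, by Theorem~\ref{thm:boundary} and Corollary~\ref{cor:invert}. By (B), $L_qR_b$ is locally the pull-back of $L_qR(\pt)$, so it lies in $\sU_q(S)$.

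Now $R_b$ commutes with base change, and the pull-backs of $L_qR_b$ are $q$-local. So $L_qR_b$ commutes with base change. A simplicial operator acts by a partial normalization $R_b\to R_{b'}$. At each point this is a forgetful map $R(A)\to R(A')$. By Theorem~\ref{thm:boundary} and (B), it becomes an equivalence after $L_q$.
\end{proof}

The base point $*\to BW$ is a locally trivial $W$-bundle. Its fiberwise suspension spectrum is an object $\sP\in\SH(BW)$ with fiber $[W]$ and an action of $W$. We have $L_q\sP\in\sU_q(BW)$, and $\Map(\sP,\sE)=\Gamma(*,\sE)$ for all $\sE\in\SH(BW)$. Pull $\sP$ back along the map $\sG\to BW$ of Theorem~\ref{thm:germs}.

Let $c_0\in\sM_0(k)$ be $\P^1$ with its standard coordinate. It lies over the base point $\emptyset$. By Proposition~\ref{prop:contract}, there is an essentially unique null-homotopy of $\sC\to BW$ that is trivial on $c_0$. It gives a map of systems
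\[
a:[\sC/\sG]\to\sP .
\]
Over $\emptyset$, this is induced by a map of spaces $\alpha:\sM\to W$ with $\alpha(c_0)=0$.

Every object of $\SH(BW)$ becomes constant on $\sC$, and $\sC$ is contractible. As in \eqref{eq:adj}, it follows that for $G\in\SH(k)$, a map $G\wedge[\sC/\sG]\to\sP$ is determined by its value $G\to[W]$ at $c_0$. By (G2) we have $\mu(r,c_0)=f(r)$. Therefore
\begin{equation}\label{eq:mult}
a\circ\mu\simeq(\alpha\circ f)\cdot a,
\end{equation}
where the dot is the action of $W$. Over $\emptyset$, this proves (1).

Put $e=\alpha(E)\in W(k)$. By \eqref{eq:mult}, $a\circ\sigma\simeq e\cdot a$, and $e$ acts invertibly on $\sP$. So the maps $(-je)\cdot a$, for $j\ge0$, assemble to a map $\bar a:\sR\to\sP$.

We claim that $L_q\bar a$ is an equivalence. Its source and target lie in $\sU_q(\sG)$, so we may test on maps to an object $\sE\in\sU_q(\sG)$. By Theorem~\ref{thm:germs} and Lemma~\ref{lem:unip}, $\sU_q(\sG)=\sU_q(BW)$. Hence
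\[
\Map(\sP,\sE)=\Gamma(c_0,\sE)=\Gamma(\sC,\sE)=\Map([\sC/\sG],\sE),
\]
and this identification is given by $a^*$. It carries the action of $e$ to that of $\sigma$, so $\sigma$ acts invertibly on the last space. Thus $\Map(\sR,\sE)$, the limit along $\sigma$, is also $\Map(\sP,\sE)$. This proves the claim.

Taking the fiber over $\emptyset$, we find that $R\to[W]$ is a slice equivalence. In particular $H^0(W,\Z)=H^0(R,\Z)$. Now $R$ is the sum over $i\in\Z$ of the $\colim_j[\sM_{i+j}]$, and each $\sM_g$ is connected. So there is a unique locally constant function on $W$ with the value $i$ on the $i$th summand. The map $R\to[W]$ respects the two decompositions by $\Z$. Hence $M_{\infty,1}\to[W_0]$ is a slice equivalence, which gives (2), and (3) for $n=1$. The general case follows from Theorem~\ref{thm:boundary}.\qed

\subsection{Consequences}
Call $G\in\SH(k)$ \emph{slice complete} if $G=\lim_qL_qG$. Motivic cohomology with any coefficients is slice complete. So are algebraic cobordism and algebraic $K$-theory, since their $q$-effective covers are $q$-connective. A slice equivalence induces an isomorphism on $G$-cohomology for every such $G$.

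\begin{cor}
For every slice complete $G$, we have
\[
G^{*,*}(M_{\infty,n})\cong G^{*,*}(\Omega^\infty_0\MT).
\]
The slice completion of $M_{\infty,n}$ depends neither on $E$ nor on $n$. The map $\bigvee_g[M^2_g]\to[W]$ is multiplicative, its target is a commutative and cocommutative Hopf algebra, and it becomes a slice equivalence after $E$ is inverted.
\end{cor}

\begin{proof} This is Theorem~\ref{thm:main}, together with the fact that $W$ is a grouplike commutative monoid.\end{proof}

With finite coefficients, the completion can often be removed.

\begin{cor}\label{cor:finite}
Suppose that $k$ has finite cohomological dimension. Then for every $N\ge1$, the map $M_{\infty,n}\to[\Omega^\infty_0\MT]$ induces an isomorphism on Voevodsky motives with $\Z/N$-coefficients.
\end{cor}

\begin{proof}
Let $C$ be the motive of the cone, reduced modulo $N$. It is connective for the homotopy $t$-structure, and $q$-effective for every $q$. Suppose that $C\ne0$, and let $H$ be its lowest non-zero homology sheaf. By cancellation, $C=C'(q)[q]$ with $C'=\underline{\Hom}(\Z(q)[q],C)$. This internal Hom is $t$-exact. So $H=H_0(H'\otimes\G_m^{\otimes q})$, where $H'$ is a homotopy invariant sheaf with transfers that is killed by $N^2$.

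Let $F$ be a finitely generated field over $k$. Writing $H'$ as a quotient of Suslin homology sheaves, we see that $H(F)$ is generated by transfers from the groups $H'(L)\otimes K^M_q(L)$, with $L/F$ finite. By the norm residue theorem \cite{Voevodsky}, these groups vanish once $q$ exceeds the cohomological dimension of $F$. Thus $H$ vanishes on all such fields, so $H=0$. This is a contradiction.
\end{proof}

\begin{remk}
We do not claim that $M_{\infty,n}\to[W_0]$ is an equivalence before completion. Over $\mathbb R$ one should not expect this: as Levine points out \cite[\S8.2]{Tub}, the real points of $M_1^2$ are disconnected, so that the choice of $E$ matters there. Over an algebraically closed field, Corollary~\ref{cor:finite} shows that the motive of the cone is rational, and all its slices are zero. We do not know whether it vanishes.
\end{remk}

\end{document}
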